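\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ud}{\,\mathrm{d}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\Lc{\mathcal{L}}
\def\Nc{\mathcal{N}}
\def\Kc{\mathcal{K}}
\def\Xc{\mathcal{X}}
\def\Yc{\mathcal{Y}}
\def\Hc{\mathcal{H}}
\def\Vc{\mathcal{V}}
\def\Bc{\mathcal{B}}
\def\Gc{\mathcal{G}}
\def\tT{\widetilde\Theta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Smooth separation bubbles for the steady Triple Deck}
\author{Claude}
\date{Autonomous unpublished manuscript}

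\begin{document}
\maketitle

\begin{abstract}
The Triple Deck model is meant to carry a boundary layer through separation, where solutions of the Prandtl equations are expected to be singular. We prove that the steady Triple Deck over a suitable smooth wall has $C^\infty$ solutions on the whole half plane which start from Couette flow, separate, enclose a region of recirculating fluid, reattach, and return to Couette flow. The number of bubbles and the points of separation and reattachment are arbitrary, and the pressure across them may be perturbed freely up to finitely many parameters. We split the linearized equation into a displacement, which is an exact symmetry, and a forward-backward problem, which is coercive by convexity. This reduces the obstruction to smoothness to finitely many linear conditions, which we impose at each step of a Nash--Moser iteration.
\end{abstract}

\setcounter{tocdepth}{1}
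\tableofcontents

\section{Introduction}

At small viscosity, the flow past a solid body is largely determined by the places where the boundary layer leaves the wall. In the simplest scenario the shear at the wall decreases to zero, the fluid next to the wall reverses direction, and further downstream the layer reattaches. The result is a closed cell of recirculating fluid, called a \emph{separation bubble}. In this paper we construct such flows as smooth solutions of the steady Triple Deck equations. The difficulty is that these equations are parabolic in the direction of the flow. Inside a bubble they are of forward-backward type, and at its endpoints the flow direction degenerates.

\subsection{Historical Overview}

For a given pressure, the steady Prandtl equations can be solved by marching downstream as long as the wall shear is positive \cite{OS}. Goldstein \cite{Go} predicted that under an adverse pressure gradient the shear vanishes like a square root, and that the solution cannot be continued. This singularity was constructed by Dalibard and Masmoudi \cite{DM}. See also \cite{SWZ}, and the recent work \cite{DGIM} on separation beyond the square-root law.

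Catherall and Mangler \cite{CM} found numerically that the singularity disappears when the pressure is treated as an unknown. The Triple Deck \cite{St,Ne,Me} is the asymptotic model in which the pressure is such an unknown, coupled to the displacement of the layer. Its version for flow over a hump is due to Smith \cite{Sm}, and computations show smooth closed bubbles \cite{SBJH}. The regime of small bubbles is described formally by the theory of marginal separation \cite{Ru,SSK}.

The rigorous theory of the Triple Deck began with the local well-posedness theorem of Iyer and Vicol \cite{IV} for the unsteady system with analytic data. The role of regularity in the linearized problem was then studied in \cite{DGV,GIM}. For the steady system, Iyer and Maekawa \cite{IMa} proved that Couette flow is locally rigid, and Dong, Wang, Wu and Zhang \cite{DWWZ} constructed classical solutions near Couette flow over a rough wall. These steady flows are attached.

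Steady reversed flow has been treated for the Prandtl equations by Iyer and Masmoudi \cite{IM}, and by Dalibard, Marbach and Rax \cite{DMR}. Both works perturb a flow which is already reversed, in a region that contains no point of separation or reattachment, and prescribe data wherever fluid enters that region. To our knowledge, no steady solution with a closed separation bubble has been constructed for the Triple Deck.

\subsection{Triple Deck equations}

Let the wall be the graph of a function $F$, and let $y>0$ be the height above it. The steady Triple Deck system reads
\begin{subequations}\label{eq:TD}
\begin{align}
&u\p_xu+v\p_yu=-p'(x)+\p_y^2u,\qquad \p_xu+\p_yv=0, \label{eq:TD:a}\\
&u|_{y=0}=v|_{y=0}=0,\qquad \lim_{x\to-\infty}(u-y)=0,\qquad \lim_{y\to\infty}(u-y)=A(x)+F(x),\label{eq:TD:b}\\
&p(x)=\frac1\pi\, p.v.\int_\RR\frac{A'(\bar x)}{x-\bar x}\ud\bar x=|\p_x|A(x).\label{eq:TD:c}
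\end{align}
\end{subequations}
For $F=0$ this is the steady form of the system in \cite{IV}. We write $\psi=\int_0^yu$ for the stream function and $\tau(x)=\p_yu(x,0)$ for the wall shear.

\subsection{Main result and functional setting}

\subsubsection{Graded norms}

Fix points $x_1<\dots<x_{2N}$. After a translation we may assume $x_1>1$, and we fix $L>x_{2N}$. We call a smooth function on $I\times[0,\infty)$ \emph{rapidly decreasing} if each of its derivatives is $O(y^{-m})$ for all $m$, locally uniformly in $x\in I$. We set
\[
\norm{f}_n=\sum_{i+j+l\le n}\norm{y^l\p_x^i\p_y^jf}_{L^2([1,L]\times\RR_+)},\qquad |g|_n=\norm{g}_{H^n(1,L)} .
\]
These norms obey the usual interpolation and tame product inequalities. In particular, every term in $\norm{f}_n$ other than $\norm{\p_y^nf}_0$ is at most $\eta\norm{\p_y^nf}_0+C_\eta(\norm{\p_x^nf}_0+\norm{\brak{y}^nf}_0)$, for any $\eta>0$.

We say that a function is \emph{flat} if it vanishes to infinite order at $x=1$. Let $\Xc$ be the space of flat rapidly decreasing functions on $[1,L]\times[0,\infty)$, and $\Yc$ the space of flat functions in $C^\infty[1,L]$.

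\subsubsection{Representation of the solution}

Our unknown is the vorticity $\Omega=\p_yu$, which we call \emph{regular} if $\Omega-1$ is rapidly decreasing. With $I_y[f]=\int_0^yf$, we associate to it
\[
U=I_y[\Omega],\quad \Psi=I_y[U],\quad V=-\Psi_x,\quad \Theta=\Omega_y,\quad \tau=\Omega|_{y=0},\quad P=\Theta|_{y=0}.
\]
The pair $(u,v)=(U,V)$ satisfies the no-slip condition. It solves \eqref{eq:TD:a}, with $p'=P$, if and only if
\begin{equation}\label{eq:N}
\Nc(\Omega):=U\Omega_x+V\Omega_y-\Omega_{yy}=0 .
\end{equation}
The total displacement is then $A+F=\int_0^\infty(\Omega-1)\ud y$.

\subsubsection{Main Theorem and Overview of Proof}

\begin{theorem}[\bf Main Theorem]\label{thm:main}
Let $N\ge1$ and $1<x_1<\dots<x_{2N}<L$. There exist $F\in C^\infty(\RR)$ and a solution of \eqref{eq:TD} which is $C^\infty$ on $\RR\times[0,\infty)$, with regular vorticity, such that the following hold.
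\begin{enumerate}
\item[(i)] The wall shear vanishes exactly at $x_1,\dots,x_{2N}$. These zeros are simple, and $\tau<0$ on the intervals $(x_{2j-1},x_{2j})$.
\item[(ii)] The set $\{\psi<0\}$ is the union of $N$ bubbles $\{x_{2j-1}<x<x_{2j},\ 0<y<b_j(x)\}$. Each $b_j$ is smooth up to the endpoints, where $b_j=0$ and $b_j'=-3\tau'/p'\neq0$. Each bubble contains closed streamlines, and $u>0$ at every point with $y>0$ outside the bubbles.
\item[(iii)] The pressure is compactly supported, and $F$, $A$ and $\sup_y|u-y|$ tend to zero as $x\to\pm\infty$.
\end{enumerate}
Moreover, such flows form a family of finite codimension in the pressure. There exist $P^0,g_1,\dots,g_{4N}\in C^\infty[1,L]$, an integer $n_1$ and $\eps>0$ such that, for every $q\in\Yc$ with $|q|_{n_1}\le\eps$, there are a wall and a solution as above with
\begin{equation}\label{eq:press}
p'-P^0-q\in\operatorname{span}(g_1,\dots,g_{4N})\qquad\text{on }[1,L].
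\end{equation}
\end{theorem}

\begin{remark}[Scope]
The problem is solved in inverse form: the wall is an output of the construction, and \eqref{eq:TD:c} enters only when $F$ is determined. We do not prove existence for a prescribed wall, nor that the walls in Theorem~\ref{thm:main} form an open set. The reversed flow that we construct is weak. The finite-dimensional correction in \eqref{eq:press} cannot be dropped at the linearized level; see Remark~\ref{rem:obstruction}.
\end{remark}

The proof starts from the invariance of \eqref{eq:N} under $y\mapsto y+a(x)$. Because of it, a perturbation of $\Omega$ splits as $\zeta+a\Theta$, where $\zeta$ carries no displacement. This plays the role of the lift of the displacement in \cite{IV}, with the difference that our lift solves the linearized equation. The function $\zeta$ solves a forward-backward problem with a Neumann condition given by the pressure gradient. It produces a slip velocity $s$ at the wall, and the no-slip condition becomes
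\begin{equation}\label{eq:intro}
s+a\tau=0 .
\end{equation}

The problem for $\zeta$ does not degenerate at separation. Under an adverse pressure gradient the profile $U$ is convex near the wall, and the weight $1/\Theta$ removes the loss of derivative caused by $V$. This cancellation comes from the hydrostatic Euler equations \cite{Br,MW}, and it was applied to concave Triple Deck profiles in \cite{GIM}. We need convexity only near the wall, and we obtain tame estimates of all orders from a compactness inequality for the Rayleigh operator.

All the degeneracy thus lies in \eqref{eq:intro}, which has a smooth solution $a$ exactly when $s$ vanishes at the zeros of $\tau$. We use the pressure to enforce this. The map from the pressure gradient to the slip has dense range, by Titchmarsh's theorem, when the background is the self-similar flow with zero wall shear. (This flow is the analogue of Stratford's \cite{Str}.) Density also gives an approximate solution, in which the square of the wall shear is an affine functional of the pressure, as in \cite{Ru,SSK}. A Nash--Moser scheme with an approximate right inverse, in the spirit of \cite{Ze,Ha}, makes it exact. Finally, we join it to Couette flow on both sides by comparison arguments for attached flows.

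\begin{remark}[Notation]
Constants in $\les$ and $O(\cdot)$ may depend on $L$, on the points $x_j$ and on the order of the norm, but not on the small parameter $\delta$ unless stated. We fix a smooth $\chi:\RR\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and we set $\Pi(x)=\prod_j(x-x_j)$.
\end{remark}

\section{The displacement-vorticity splitting}

\subsection{Self-similar flows}

For $x>0$, the stream function $\Psi=x^{2/3}f(y/x^{1/3})$ gives a solution of \eqref{eq:N} if
\[
f''''+\tfrac23ff'''=0,\qquad f(0)=f'(0)=0,\qquad f''(\infty)=1 .
\]
First solve the equation with data $(f,f',f'',f''')(0)=(0,0,\sigma,1)$, where $\sigma\in[0,1]$. Then $f'''=\exp(-\frac23\int_0 f)\in(0,1]$. Hence $f$ is global and grows at least quadratically, and $f''$ increases to a limit $\lambda(\sigma)>0$ faster than exponentially. By Gronwall's inequality the $\sigma$-derivatives of $f$ grow at most polynomially, so $f'''$ depends smoothly on $\sigma$ in the Schwartz class. Now replace $f$ by $\beta f(\beta\,\cdot)$ with $\beta=\lambda^{-1/3}$, and take $\delta=\sigma/\lambda(\sigma)$ as the parameter.

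For small $\delta\ge0$ this gives regular solutions $S^\delta=f_\delta''(y/x^{1/3})$ on $x>0$, smooth in $\delta$, with
\begin{equation}\label{eq:S}
S^\delta|_{y=0}=\delta,\qquad \p_yS^\delta>0,\qquad P^\delta=\kappa_\delta\,x^{-1/3},\qquad\kappa_\delta>0 .
\end{equation}
We write $S=S^0$ and $P_*=\kappa_0x^{-1/3}$. The wall shear of $S$ vanishes identically.

\subsection{The linearized equation}

To a rapidly decreasing $\zeta$ we associate $\varphi$ and the slip $s$ by
\[
\varphi_{yy}=\zeta,\qquad \varphi|_{y=0}=0,\qquad \varphi_y|_{y=\infty}=0,\qquad s=s[\zeta]=\varphi_y|_{y=0}=-\int_0^\infty\zeta\ud y .
\]
For regular $\Omega$ we define
\begin{equation}\label{eq:L}
\Lc_\Omega\zeta=U\zeta_x-\Theta\varphi_x-\zeta_{yy}+\Bc\zeta,\qquad \Bc\zeta=V\zeta_y+\Omega_x\varphi_y .
\end{equation}

\begin{lemma}\label{lem:split}
If $s[\zeta]+a\tau=0$ for a smooth function $a(x)$, then $\omega=\zeta+a\Theta$ satisfies
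\[
D\Nc(\Omega)\omega=\Lc_\Omega\zeta+a\,\p_y\Nc(\Omega),\qquad \omega_y|_{y=0}=\zeta_y|_{y=0}-a\,\Nc(\Omega)|_{y=0}.
\]
\end{lemma}

\begin{proof}
The stream function of $\omega$ is $I_y[I_y[\omega]]=\varphi+aU-(s+a\tau)y=\varphi+aU$. The part $\varphi$ contributes $\Lc_\Omega\zeta$. The part $aU$ contributes
\[
a\Omega\Omega_x+U(a\Theta)_x-(aU)_x\Theta+aV\Theta_y-a\Theta_{yy}=a\,\p_y\Nc(\Omega),
\]
since the terms with $a'$ cancel and $V_y=-U_x$. The second identity follows from $\Nc(\Omega)=-\Theta_y$ at $y=0$.
\end{proof}

\section{Tame estimates and the proof of the Main Theorem}

In this section we prove Theorem~\ref{thm:main} from two results, which are established in Section~\ref{sec:linear} and Appendix~\ref{sec:attached} respectively.

\subsection{Linear estimates and attached flows}

\begin{lemma}[\bf Main Linear Lemma]\label{lem:main}
There is $\eps_0>0$ with the following property. Let $\Omega$ be regular on $[1,L]$, with $\norm{\Omega-S}_{10}\le\eps_0$, $\tau(1)\ge0$ and $\tau(L)\ge0$. For every $f\in\Xc$ and $g\in\Yc$ there is a unique $\zeta\in\Xc$ such that
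\begin{equation}\label{eq:lin}
\Lc_\Omega\zeta=f,\qquad \zeta_y|_{y=0}=g .
\end{equation}
For all $n\ge0$ it satisfies
\begin{equation}\label{eq:tame}
\norm{\zeta}_n\les\norm{f}_{n+8}+|g|_{n+8}+\norm{\Omega-S}_{n+8}\big(\norm{f}_8+|g|_8\big).
\end{equation}
\end{lemma}

The background $\Omega$ need not solve \eqref{eq:N}, and $\tau$ may change sign in $(1,L)$.

\begin{proposition}[\bf Attached flows]\label{prop:att}
\leavevmode
\begin{enumerate}
\item[(a)] Fix a small $\delta>0$. For small $\ell>0$ there is a positive regular solution $\Omega^\ell$ of \eqref{eq:N} on $(-\infty,L]$, equal to $1$ for $x\le0$ and with $P\ge0$, such that $\norm{\Omega^\ell-S^\delta}_n\to0$ as $\ell\to0$, for every $n$.
\item[(b)] Let $\Omega$ be a regular solution on $(-\infty,L]$, equal to $1$ for $x\le0$, with $P\ge0$, $P(L)>0$ and $\Omega(L,\cdot)>0$. Then $\Omega$ extends to a regular solution on $\RR$ which is positive for $x\ge L$. The extension can be chosen so that $p=\int_{-\infty}^xP$ has compact support and zero integral, and $\norm{\Omega(x,\cdot)-1}_{L^1}\to0$ as $x\to\infty$.
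\end{enumerate}
\end{proposition}

\subsection{The slip at zero wall shear}

For $g\in\Yc$, let $\zeta$ solve \eqref{eq:lin} with $\Omega=S$ and $f=0$, and set $\Kc g=s[\zeta]\in\Yc$.

\begin{lemma}\label{lem:dense}
The range of $\Kc$ is dense in $\Yc$ for the $C^2$ norm.
\end{lemma}

\begin{proof}
We first show that if $\Kc g=0$ on an interval $[1,x']$, then $g=0$ there. The coefficients associated with $S$ obey $U\simeq\min(y,y^2)$, $|U_x|+|V|\les U$ and $0<\Theta\les1$. Integrating $\Lc_S\zeta=0$ from $y=\infty$ gives
\[
U\varphi_{xy}-S\varphi_x+U_x\varphi_y+V\zeta-\zeta_y=-\varphi_x(x,\infty).
\]
We multiply by $\varphi_{xy}$, which vanishes at the wall for $x\le x'$, and obtain
\[
\int_0^\infty\Big(U\varphi_{xy}^2+\tfrac12\Theta\varphi_x^2\Big)\ud y+\tfrac12\varphi_x(x,\infty)^2+\frac12\frac{d}{dx}\int_0^\infty\zeta^2\ud y=-\int_0^\infty(U_x\varphi_y+V\zeta)\varphi_{xy}\ud y .
\]
Let $[\![\,\cdot\,]\!]$ denote integration over $[1,x']\times\RR_+$ against $e^{-2\gamma x}$, with $\gamma\ge1$. Then
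\[
E:=[\![U\varphi_{xy}^2+\Theta\varphi_x^2+\gamma\zeta^2]\!]\les[\![U\varphi_y^2]\!]+[\![U\zeta^2]\!].
\]
Poincar\'e's inequality in $x$ gives $[\![U\varphi_y^2]\!]\les\gamma^{-2}E$. Testing $\Lc_S\zeta=0$ with $(1-\chi(y))^2\zeta$ gives
\[
\gamma[\![(1-\chi)^2U\zeta^2]\!]\les[\![\zeta^2+\Theta\varphi_x^2+U\varphi_y^2]\!]\les E ,
\]
so that $[\![U\zeta^2]\!]\les\gamma^{-1}E$. For large $\gamma$ we conclude that $E=0$. Hence $\zeta$ and $g$ vanish for $x\le x'$.

Next we use that $S$ is invariant under $(x,y)\mapsto(\lambda x,\lambda^{1/3}y)$. Put $\xi=\log x$ and extend flat functions by zero to $\xi<0$. By uniqueness in Lemma~\ref{lem:main}, the map $\widehat\Kc:x^{1/3}g\mapsto x^{-1/3}\Kc g$ commutes with translations of $\xi$ to the right. It is continuous by \eqref{eq:tame}, so it commutes with convolution by functions $h$ supported in $\xi\ge0$.

Let $k=\widehat\Kc(e^{-1/\xi})$. By the first step, $k$ does not vanish identically on any interval $[0,\eta]$. Titchmarsh's theorem \cite{Ti} says that for such $k$, and $h\in L^2(0,T)$, the identity $k*h=0$ on $(0,T)$ forces $h=0$. The adjoint of $h\mapsto k*h$ is the same operator conjugated by $\xi\mapsto T-\xi$. So the functions $k*h$, with $h$ smooth, are dense in $L^2(0,\log L)$, and they belong to the range of $\widehat\Kc$. To approximate a flat function in $C^2$, approximate its third derivative by $k*h$ in $L^2$, and replace $h$ by its third primitive.
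\end{proof}

By Lemma~\ref{lem:dense} we may fix $g_1,\dots,g_{4N}\in\Yc$ such that
\begin{equation}\label{eq:basis}
\text{the vectors }\ \big(\Kc g_i(x_j),(\Kc g_i)'(x_j)\big)_{j\le2N},\quad i\le4N,\ \text{ form a basis of }\RR^{4N}.
\end{equation}
Choose a smooth $\tau_0$ with $\tau_0-1\in\Yc$ and $\tau_0/\Pi>0$ on $[1,L]$. Take $g\in\Yc$ such that $\mu=1-2P_*\Kc g$ is close to $\tau_0^2$ in $C^2$. After adding a small combination of the $g_i$ to $g$, we have $\mu=\mu'=0$ at each $x_j$. Then $\mu/\Pi^2$ is smooth and positive, and $\hat\tau=\Pi\sqrt{\mu/\Pi^2}$ satisfies
\begin{equation}\label{eq:marginal}
\hat\tau^2=1-2P_*\Kc g,\qquad \hat\tau-1\in\Yc,\qquad \hat\tau/\Pi>0 .
\end{equation}

\subsection{The approximate solution}

\begin{lemma}\label{lem:app}
Fix an integer $n_1$. For every small $\delta>0$ there are $\ell>0$ and a regular function $\Omega^0$ on $[1,L]$, with $\Omega^0-\Omega^\ell\in\Xc$ and $\Omega^0(x_j,0)=0$ for all $j$, such that for $n\le n_1$
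\[
\norm{\Omega^0-S}_n\les\delta,\qquad \norm{\Nc(\Omega^0)}_n\les\delta^3,\qquad |\Omega^0(\cdot,0)-\delta\hat\tau|_n\les\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta,\varphi$ be the solution defining $\Kc g$ in \eqref{eq:marginal}, and let $b=(\hat\tau-1)/P_*\in\Yc$. Denote by $U^\delta,\Psi^\delta$ the primitives of $S^\delta$. For a function $c\in\Yc$ of size $O(1)$, set
\[
\Psi^a=\Psi^\delta+\delta b\,U^\delta+\tfrac12\delta^2b^2S^\delta+\delta^2\varphi+\delta^2c\,U^\delta .
\]
The expression $G(\Psi)=\Psi_y\Psi_{xyy}-\Psi_x\Psi_{yyy}-\Psi_{yyyy}$ is quadratic, and it commutes with the substitution $y\mapsto y+a(x)$. The first three terms of $\Psi^a$ are the Taylor expansion of $\Psi^\delta(x,y+\delta b)$. Also $DG(\Psi^\delta)(cU^\delta)=0$, and $DG(\Psi^\delta)\varphi=\Lc_S\zeta+O(\delta)=O(\delta)$. Therefore $G(\Psi^a)=O(\delta^3)$ in every norm $\norm{\cdot}_n$.

At the wall, \eqref{eq:S} gives $\Psi^a=O(\delta^3)$ and
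\begin{align*}
\Psi^a_y&=\delta^2\big(b+\tfrac12b^2P_*+\Kc g\big)+O(\delta^3)=\delta^2\Big(\frac{\hat\tau^2-1}{2P_*}+\Kc g\Big)+O(\delta^3)=O(\delta^3),\\
\Psi^a_{yy}&=\delta+\delta bP^\delta+O(\delta^2)=\delta\hat\tau+O(\delta^2).
\end{align*}
The function $c$ contributes $\delta^2cP^\delta$ to the last line, so we may choose it such that $\Omega^a=\Psi^a_{yy}$ vanishes at the points $(x_j,0)$. The stream function of $\Omega^a$ differs from $\Psi^a$ by an affine function of $y$ of size $O(\delta^3)$. Thus $\Nc(\Omega^a)=O(\delta^3)$, and $\Omega^a-S^\delta\in\Xc$.

Finally, let $\Omega^0=\Omega^a+\chi_1(x)(\Omega^\ell-S^\delta)$, where the cutoff $\chi_1$ equals $1$ near $x=1$ and vanishes on $[x_1,L]$. By Proposition~\ref{prop:att}(a) we can take $\ell$ so small that $\norm{\Omega^\ell-S^\delta}_{n_1+4}\le\delta^3$.
\end{proof}

\subsection{The iteration}

Let $P^0=\Omega^0_y|_{y=0}$, and let $q\in\Yc$ satisfy $|q|_{n_1}\le\delta^3$. Let $\Xc_0$ be the space of $w\in\Xc$ which vanish at the points $(x_j,0)$. For $z=(w,\lambda)\in\Xc_0\times\RR^{4N}$ we set $\Omega=\Omega^0+\delta w$ and
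\[
\Phi(z)=(\Phi_1,\Phi_2)=\delta^{-2}\Big(\Nc(\Omega),\ \Omega_y|_{y=0}-P^0-q-\delta^2\sum_i\lambda_ig_i\Big)\in\Xc\times\Yc .
\]
The norm of a pair is the sum of the norms of its components. The map $\Phi$ is quadratic:
\[
\Phi(z+\dot z)=\Phi(z)+D\Phi(z)\dot z+Q(\dot z),\qquad Q(\dot z)=\big(I_y[\dot w]\dot w_x-I_y[I_y[\dot w_x]]\dot w_y,\ 0\big).
\]
For a fixed sufficiently large integer $r$, and for $\norm{z}_r\le1$, we have $\norm{\Phi(0)}_0\les\delta$ and
\begin{equation}\label{eq:Phi}
\norm{\Phi(z)}_n\les\delta^{-1}(1+\norm{z}_{n+r}),\qquad \norm{D\Phi(z)\dot z}_0\les\delta^{-1}\norm{\dot z}_r,\qquad\norm{Q(\dot z)}_0\les\norm{\dot z}_r^2 .
\end{equation}
In this subsection the estimates hold for all $n$, and their constants are independent of $\delta$ when $n+r\le n_1$.

\begin{lemma}\label{lem:inverse}
If $r$ is large enough, there is $c_0\in(0,1)$ such that the following holds for small $\delta$. For $\norm{z}_r\le c_0$ and $h\in\Xc\times\Yc$, there exist $\dot z\in\Xc_0\times\RR^{4N}$ and $a\in\Yc$ with
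\begin{align}
D\Phi(z)\dot z&=h+a\,\big(\p_y\Phi_1(z),\,-\Phi_1(z)|_{y=0}\big),\label{eq:inv1}\\
\norm{\dot z}_n+|a|_n&\les\norm{h}_{n+r}+(1+\norm{z}_{n+r})\norm{h}_r .\label{eq:inv2}
\end{align}
\end{lemma}

\begin{proof}
Division by $\Pi$ is bounded from $H^{n+1}$ to $H^n$ on functions which vanish at the $x_j$. By \eqref{eq:marginal} and Lemma~\ref{lem:app}, for $c_0$ and $\delta$ small we therefore have
\begin{equation}\label{eq:tau}
\tau=\delta\,\Pi\,\varrho,\qquad \varrho\ge c>0,\qquad|\varrho|_n\les1+\norm{w}_{n+2}.
\end{equation}
In particular $\tau(1),\tau(L)>0$. Since $\norm{\Omega-S}_r\les\delta$, Lemma~\ref{lem:main} applies. Let $\zeta$ solve
\[
\Lc_\Omega\zeta=\delta^2h_1,\qquad\zeta_y|_{y=0}=\delta^2\Big(h_2+\sum_i\dot\lambda_ig_i\Big).
\]
We choose $\dot\lambda$ so that the slip $s=s[\zeta]$ obeys
\begin{equation}\label{eq:cond}
s(x_j)=0,\qquad s'(x_j)-\tau'(x_j)\,\frac{\zeta(x_j,0)}{P(x_j)}=0,\qquad j\le2N .
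\end{equation}
To see that this is possible, let $\zeta_i^\Omega$ solve \eqref{eq:lin} with data $(0,g_i)$. Then $\Lc_\Omega(\zeta_i^\Omega-\zeta_i^S)=(\Lc_S-\Lc_\Omega)\zeta_i^S$, and \eqref{eq:tame} gives $\norm{\zeta_i^\Omega-\zeta_i^S}_4\les\delta$. Also $\tau'=O(\delta)$. After division by $\delta^2$, the matrix of the system \eqref{eq:cond} is thus within $O(\delta)$ of the invertible matrix in \eqref{eq:basis}. So $\dot\lambda$ is determined, and $|\dot\lambda|\les\norm{h}_r$.

Set $a=-s/\tau$ and $\dot w=\delta^{-1}(\zeta+a\Theta)$. The first condition in \eqref{eq:cond} says that $a$ is smooth, and the second that $\dot w\in\Xc_0$. Lemma~\ref{lem:split} gives \eqref{eq:inv1}. By \eqref{eq:tame} and \eqref{eq:tau}, both $\delta^{-2}\norm{\zeta}_n$ and $\delta^{-1}|a|_n$ are bounded by the right side of \eqref{eq:inv2}, and so is $\norm{\dot w}_n$.
\end{proof}

We also need smoothing operators $J_\theta$ on $\Xc_0$, for $\theta\ge1$, with
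\begin{equation}\label{eq:J}
\norm{J_\theta w}_n\les\theta^{n-j}\norm{w}_j,\qquad\norm{(1-J_\theta)w}_j\les\theta^{j-n}\norm{w}_n,\qquad2\le j\le n .
\end{equation}
Take a Schwartz function $k$ supported in $[0,\infty)$, with integral one and vanishing higher moments. Extend $w$ by zero to $x<1$ and form
\[
\chi(y/\theta)\iint k(t)k(t')\,w(x-t/\theta,\,y+t'/\theta)\ud t\ud t' .
\]
This operator preserves $\Xc$ and satisfies \eqref{eq:J}. Composing it with a fixed projection of $\Xc$ onto $\Xc_0$, which subtracts multiples of the values at $(x_j,0)$, keeps \eqref{eq:J}. We let $J_\theta$ act as the identity on $\lambda$.

\begin{proposition}\label{prop:NM}
For a suitable $n_1$ and all small $\delta$, there is $z\in\Xc_0\times\RR^{4N}$ with $\norm{z}_r\le c_0$ and $\Phi(z)=0$.
\end{proposition}

\begin{proof}
Let $\theta_0=\delta^{-1/2}$ and $\theta_{k+1}=\theta_k^{3/2}$, so that $\delta^{-1}\le\theta_k^2$. Starting from $z_0=0$, let $\dot z_k,a_k$ be given by Lemma~\ref{lem:inverse} with $z=z_k$ and $h=\Phi(z_k)$, and put $z_{k+1}=z_k-J_{\theta_k}\dot z_k$. We take $m$ large depending only on $r$, and $n_1=m+r$. We claim that
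\begin{equation}\label{eq:ind}
\norm{z_k}_r\le c_0,\qquad\norm{\Phi(z_k)}_0\le\theta_k^{-1},\qquad H_k:=1+\norm{z_k}_m\le\theta_k^{4r+6}.
\end{equation}
This holds for $k=0$. Assume it up to $k$. By \eqref{eq:Phi} and \eqref{eq:inv2},
\[
\norm{\Phi(z_k)}_{m-r}+\norm{\dot z_k}_{m-2r}\les\theta_k^2H_k\le\theta_k^{4r+8}.
\]
For $m$ large, interpolation gives $\norm{\Phi(z_k)}_r\les\theta_k^{-9/10}$. Then \eqref{eq:inv2} gives $\norm{\dot z_k}_0+|a_k|_0\les\theta_k^{-9/10}$, and a second interpolation gives $\norm{\dot z_k}_r\les\theta_k^{-4/5}$. Summing in $k$, we obtain the first bound in \eqref{eq:ind} for $k+1$ when $\delta$ is small. The third follows from $H_{k+1}\les\theta_k^{2r+2}H_k\le\theta_k^{-1}\theta_{k+1}^{4r+6}$. For the second, we write
\[
\Phi(z_{k+1})=-a_k\big(\p_y\Phi_1(z_k),-\Phi_1(z_k)|_{y=0}\big)+D\Phi(z_k)(1-J_{\theta_k})\dot z_k+Q(J_{\theta_k}\dot z_k).
\]
Hence $\norm{\Phi(z_{k+1})}_0\les\theta_k^{-8/5}+\theta_k^{7r+10-m}$, which is at most $\theta_k^{-3/2}$ for $m\ge7r+12$ and $\delta$ small. This proves \eqref{eq:ind}.

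Now fix $\delta$ and let $m'\ge m$. The same recursion gives $1+\norm{z_k}_{m'}\le C_{m',\delta}\,\theta_k^{4r+6}$, and so $\norm{\dot z_k}_{m'-2r}\le C_{m',\delta}\,\theta_k^{4r+8}$. Interpolating with the bound on $\norm{\dot z_k}_0$ shows that $\sum_k\norm{\dot z_k}_n<\infty$ for every $n$. The limit of $z_k$ is the required $z$.
\end{proof}

\subsection{Proof of the Main Theorem}

Fix a small $\delta$, set $\eps=\delta^3$, and let $\Omega=\Omega^0+\delta w$ be given by Proposition~\ref{prop:NM}. It solves \eqref{eq:N} on $[1,L]$ and satisfies \eqref{eq:press}. Since $\Omega-\Omega^\ell$ is flat, $\Omega$ continues smoothly by $\Omega^\ell$ to $x\le1$. Since $\norm{\Omega-S}_r\les\delta$, for $x\in[1,L]$ we have $\Theta>0$ when $y\le2$, and $\Omega,U,\Psi>0$ when $y\ge1$. By \eqref{eq:tau} we get $\Omega(L,\cdot)>0$, and Proposition~\ref{prop:att}(b) extends $\Omega$ to all $x\in\RR$. Define
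\[
A(x)=-\frac1\pi\int_\RR\log|x-\bar x|\,p(\bar x)\ud\bar x,\qquad F(x)=\int_0^\infty(\Omega-1)\ud y-A(x).
\]
As $p\in C_c^\infty$ has zero integral, $A$ is smooth, $A=O(|x|^{-1})$, and $|\p_x|A=p$. Thus \eqref{eq:TD} holds. Property (iii) follows from $\sup_y|u-y|\le\norm{\Omega(x,\cdot)-1}_{L^1}$. Property (i) follows from \eqref{eq:tau} and the positivity of $\Omega$ for $x\notin[1,L]$.

For (ii), only the region $[1,L]\times[0,1]$ needs attention. There
\[
\Psi/y^2=\int_0^1(1-t)\,\Omega(x,ty)\ud t=\tfrac12\tau+\tfrac16Py+O(y^2)
\]
has a positive $y$-derivative, and it is positive at $y=1$. The implicit function theorem gives the functions $b_j$ and their slopes. Since $U$ is strictly convex there and vanishes at the wall, $U>0$ wherever $y>0$ and $\Psi\ge0$. The negative level sets of $\Psi$ are compact, so by Sard's theorem almost all of them are unions of closed streamlines. \qed

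\begin{remark}\label{rem:obstruction}
Suppose that $\omega\in\Xc$ solves the linearization of \eqref{eq:N} at this solution, with pressure gradient $g=\omega_y|_{y=0}$. Put $a=\int_0^\infty\omega\ud y$ and $\zeta=\omega-a\Theta$. Then $s[\zeta]+a\tau=0$, and by Lemma~\ref{lem:split} the function $\zeta$ solves \eqref{eq:lin} with data $(0,g)$. Hence $s[\zeta](x_j)=0$ for all $j$. By the proof of Lemma~\ref{lem:inverse}, these are $2N$ independent linear conditions on $g$. So an arbitrary change of the pressure is incompatible, at first order, with smooth separation. The other $2N$ parameters in \eqref{eq:press} keep the points $x_j$ fixed.
\end{remark}

\section{Proof of the Main Linear Lemma}\label{sec:linear}

Subtracting $g(x)ye^{-y}$ from $\zeta$, we may assume that $g=0$. We write $\Lc=\Lc_\Omega$ and prove
\begin{equation}\label{eq:goal}
\norm{\zeta}_n\les K_n:=\norm{f}_{n+2}+b_n\norm{f}_3,\qquad b_n:=1+\norm{\Omega-1}_{n+4},
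\end{equation}
which implies \eqref{eq:tame}. For $\eps_0$ small there is $c>0$ such that
\begin{equation}\label{eq:struct}
\Theta\ge c\ \ (y\le2),\qquad \Omega\ge c,\ \ U\ge cy\ \ (y\ge1),\qquad U\ge c\min(y,y^2)-C\eps_0^2\ \ (y\ge0).
\end{equation}
Moreover $U\ge0$ at $x=1$ and at $x=L$. We never use the relation $V_y=-U_x$ in this section. All the estimates therefore remain valid, uniformly in $R\ge1$, if $V$ is replaced by $\chi(y/R)V$.

At fixed $x$ we use the norms
\[
|\zeta|_\Hc=\norm{\brak{y}^2\zeta}_{L^2_y},\qquad|\zeta|_\Vc=\norm{\brak{y}^{5/2}\zeta}_{L^2_y}+\norm{\brak{y}^2\zeta_y}_{L^2_y},
\]
and we write $\norm{\cdot}_\Hc$, $\norm{\cdot}_\Vc$ for their $L^2$ norms in $x$. The embedding $\Vc\subset\Hc$ is compact, and $|\varphi|+|\varphi_y|\les|\zeta|_\Hc$.

\subsection{Convexification away from the wall}

Nothing is assumed on the sign of $\Theta$ for large $y$. We replace it by the positive function
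\[
\tT=\chi(y)\Theta+(1-\chi(y))\brak{y}^{-4}\simeq\brak{y}^{-4}.
\]
Define
\[
\Gc h=U\int_y^\infty U^{-2}h\ud y'\quad(y\ge1),\qquad Tf=f+(\tT-\Theta)\,\Gc I_y[f].
\]
The factor $\tT-\Theta$ vanishes for $y\le1$ and is bounded in $\Hc$. The operator $\Gc$ maps $L^\infty+L^2$ to $L^\infty$. In particular $T$ is bounded on $\Hc$.

If $\zeta_y|_{y=0}=0$, then $I_y[\Lc\zeta]=U\varphi_{xy}-\Omega\varphi_x-\zeta_y+I_y[\Bc\zeta]$. Since $\Gc(U\varphi_{xy}-\Omega\varphi_x)=-\varphi_x$, we find
\begin{equation}\label{eq:TL}
T\Lc\zeta=\widetilde\Lc\zeta:=U\zeta_x-\tT\varphi_x-\zeta_{yy}+\Bc\zeta+\mathcal R\zeta,\qquad\mathcal R\zeta=(\tT-\Theta)\,\Gc\big(I_y[\Bc\zeta]-\zeta_y\big).
\end{equation}
The remainder contains no $x$-derivative of $\zeta$, and $|\mathcal R\zeta|_\Hc\les|\zeta|_\Hc+|\zeta_y|_\Hc$.

\begin{lemma}\label{lem:compact}
At each $x$, the operator $T$ is injective on $L^1(\RR_+)$. Moreover, for every $\eta>0$ there are $C_\eta$ and $y_\eta$, independent of $x$ and $\Omega$, such that for $\Theta^\flat\in\{\Theta,\tT\}$ and $\zeta\in\Vc$,
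\begin{equation}\label{eq:ehr}
|\zeta|_\Hc\le\eta|\zeta|_\Vc+C_\eta\norm{U\zeta-\Theta^\flat\varphi}_{H^{-1}(0,y_\eta)} .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $k$ is bounded on $[1,\infty)$, with $k'\to0$ at infinity, and
\begin{equation}\label{eq:k}
Uk''=\tT k,\qquad (Uk'-\Omega k)|_{y=1}=0 .
\end{equation}
Multiplying by $k/U$ gives $\int_1^\infty(k'^2+\tT k^2/U)\ud y+(\Omega k^2/U)|_{y=1}=0$, so $k=0$.

If $Tf=0$, then $f=0$ for $y\le1$. The function $k=\Gc I_y[f]$ satisfies $Uk'-\Omega k=-I_y[f]$, so $f=\Theta k-Uk''$ for $y\ge1$. Hence $k$ solves \eqref{eq:k}, and $f=0$.

If \eqref{eq:ehr} failed for some $\eta$, there would be a sequence with $|\zeta|_\Hc=1$, bounded in $\Vc$, along which $U\zeta-\Theta^\flat\varphi\to0$ in distributions. The profiles $\Omega(x,\cdot)$ are precompact in $C^2_{\rm loc}$. In the limit we obtain a profile obeying \eqref{eq:struct} and a nonzero $\zeta\in\Vc$ with $U\varphi_{yy}=\Theta^\flat\varphi$. On any interval $[0,y']$ where $\Theta^\flat=\Theta$, this integrates to $U\varphi_y=\Omega\varphi$. If $\Theta^\flat=\Theta$, then $\varphi$ is a multiple of $U$ for $y\ge1$, and it vanishes there because it is bounded. If $\Theta^\flat=\tT$, then $\varphi$ solves \eqref{eq:k}, and again it vanishes for $y\ge1$.

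On $(0,1]$ the strictly convex function $U$ has at most one zero, and this zero is simple. On each side of it $\varphi$ is a multiple of $U$. Since $\varphi\in C^1$, the two multiples agree. Thus $\varphi=0$, a contradiction.
\end{proof}

\subsection{The energy inequality}

We test $\widetilde\Lc\zeta$ with $\rho\zeta$, where $\rho=1/\tT$. The term which loses a derivative becomes exact:
\[
-\int_0^\infty\varphi_x\zeta\ud y=\int_0^\infty\varphi_{xy}\varphi_y\ud y=\frac12\frac{d}{dx}\int_0^\infty\varphi_y^2\ud y .
\]
There is no boundary contribution, because $\varphi|_{y=0}=\varphi_y|_{y=\infty}=0$. The diffusion and the term $V\zeta_y$ are integrated by parts, using $\zeta_y=V=0$ at the wall and $|\rho_y|+|(\rho U)_x|+|(\rho V)_y|\les\rho$. We obtain
\begin{equation}\label{eq:energy}
\frac12\frac{d}{dx}\int_0^\infty\big(\rho U\zeta^2+\varphi_y^2\big)\ud y+\frac12\int_0^\infty\rho\zeta_y^2\ud y\le C|\zeta|_\Hc^2+\int_0^\infty\rho\,\zeta\,\widetilde\Lc\zeta\ud y .
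\end{equation}
For every $\eta>0$ we have
\[
|\zeta|_\Hc^2\le\eta\int_0^\infty\rho\zeta_y^2\ud y+C_\eta\int_0^\infty\rho\min(y,y^2)\zeta^2\ud y .
\]
By \eqref{eq:struct}, we may therefore fix $\gamma$ large, and then $\eps_0$ small, so that
\begin{equation}\label{eq:coer}
\gamma\int_0^\infty\rho U\zeta^2\ud y+\frac12\int_0^\infty\rho\zeta_y^2\ud y-C|\zeta|_\Hc^2\ge c|\zeta|_\Vc^2 .
\end{equation}
This is where the reversed flow has to be weak. We integrate \eqref{eq:energy} against $e^{-2\gamma x}$. The term at $x=L$ is nonnegative, since $U(L,\cdot)\ge0$. With \eqref{eq:TL} we conclude that
\begin{equation}\label{eq:E0}
\norm{\zeta}_\Vc\les\norm{\Lc\zeta}_\Hc\qquad\text{for all }\zeta\in\Xc\text{ with }\zeta_y|_{y=0}=0 .
\end{equation}
This proves uniqueness.

\subsection{Higher order estimates}

Let $\zeta\in\Xc$ solve \eqref{eq:lin} with $g=0$, and write $\zeta_n=\p_x^n\zeta$, $\varphi_n=\p_x^n\varphi$.

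\subsubsection{Weights}
We test $\Lc\zeta=f$ with $(1-\chi(y))^2\brak{y}^{2m}\zeta e^{-2\gamma_mx}$. On the support of this function $U\ge cy$, so $\gamma_m$ may be taken as large as we like. Treating $\Theta\varphi_x$ and $\Omega_x\varphi_y$ as sources, we get
\begin{equation}\label{eq:W}
\norm{\brak{y}^m\zeta}_0+\norm{\brak{y}^m\zeta_y}_0\les\norm{f}_m+\big(1+\norm{\Omega-1}_{m+2}\big)\big(\norm{\zeta}_\Vc+\norm{\zeta_1}_\Hc\big).
\end{equation}

\subsubsection{Tangential derivatives}
Put $Z_i=\norm{\zeta_{i+1}}_\Hc+\norm{\brak{y}^3\p_y\zeta_i}_0$. From \eqref{eq:L} and interpolation, for $n\ge1$,
\[
\norm{[\p_x^n,\Lc]\zeta}_\Hc\les\sum_{j=1}^nb_jZ_{n-j}\les Z_{n-1}+b_nZ_0 .
\]
Applying \eqref{eq:E0} to $\zeta_n$ gives
\begin{equation}\label{eq:En}
\norm{\zeta_n}_\Vc\les\norm{f}_{n+2}+\norm{\zeta_n}_\Hc+\norm{\brak{y}^3\p_y\zeta_{n-1}}_0+b_nZ_0 .
\end{equation}
The constant in front of $\norm{\zeta_n}_\Hc$ grows with $n$. It cannot be absorbed by increasing $\gamma$, because $U$ changes sign. Instead we use Lemma~\ref{lem:compact}. Differentiating the equation $n-1$ times, we have
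\[
U\zeta_n-\Theta\varphi_n=\p_x^{n-1}\big(f+\zeta_{yy}-\Bc\zeta\big)-[\p_x^{n-1},U]\zeta_x+[\p_x^{n-1},\Theta]\varphi_x .
\]
In $L^2_xH^{-1}(0,y_\eta)$ the right side is bounded by $C_\eta(\norm{f}_n+\norm{\zeta_{n-1}}_\Vc+b_n\norm{\zeta}_\Vc)$. We insert this in \eqref{eq:ehr}, interpolate $\norm{\zeta_{n-1}}_\Vc$ between $\norm{\zeta_n}_\Vc$ and $\norm{\zeta}_\Vc$, and use \eqref{eq:E0}. The outcome is
\begin{equation}\label{eq:Hn}
\norm{\zeta_n}_\Hc\le2\eta\norm{\zeta_n}_\Vc+C_\eta K_n .
\end{equation}

For $n=1$, \eqref{eq:W} with $m=3$ gives $Z_0\les\norm{\zeta_1}_\Hc+\norm{f}_3$. Then \eqref{eq:En} and \eqref{eq:Hn} yield $\norm{\zeta_1}_\Vc+Z_0\les\norm{f}_3$. Consequently the left side of \eqref{eq:W}, with $m=n+2$, is $\les K_n$. For $n\ge2$, interpolation in $x$ and H\"older's inequality in $y$ give
\[
\norm{\brak{y}^3\p_y\zeta_{n-1}}_0\les\norm{\zeta_n}_\Vc^{1-1/n}\norm{\brak{y}^{n+2}\zeta_y}_0^{1/n}\le\eta\norm{\zeta_n}_\Vc+C_\eta K_n .
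\]
Together with \eqref{eq:En} and \eqref{eq:Hn}, this proves $\norm{\zeta_n}_\Vc+\norm{\brak{y}^{n+2}\zeta}_0\les K_n$.

\subsubsection{Normal derivatives}
The bound \eqref{eq:goal} now holds for $n\le1$. For $n\ge2$ we apply $\p_y^{n-2}$ to $\zeta_{yy}=U\zeta_x-\Theta\varphi_x+\Bc\zeta-f$ and find
\[
\norm{\p_y^n\zeta}_0\les\norm{f}_n+\norm{\brak{y}\p_x\p_y^{n-2}\zeta}_0+\norm{\brak{y}\p_y^{n-1}\zeta}_0+\norm{\zeta}_{n-1}+b_n\big(\norm{\zeta}_\Hc+\norm{\zeta_1}_\Hc\big).
\]
The second and third terms on the right are at most $\eta\norm{\p_y^n\zeta}_0+C_\eta K_n$, by interpolation. Induction on $n$ gives \eqref{eq:goal}.

\subsection{Existence}

Since \eqref{eq:goal} is uniform in $R$, it suffices to solve the problem with $V$ replaced by $\chi(y/R)V$, and then let $R\to\infty$ along a subsequence. Extend $\Omega$ to $x\in\RR$, keeping \eqref{eq:struct} and the bounds on low norms up to fixed constants, so that it is independent of $x$ for large $|x|$. Extend $f$ by zero to $x<1$, and smoothly with bounded support to $x>L$. In this subsection all norms in $x$ are taken over $\RR$ with the weight $e^{-\gamma x}$. For small $\kappa>0$ consider
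\[
\widetilde\Lc\zeta-\kappa\brak{y}\,e^{\gamma x}\p_x^2(e^{-\gamma x}\zeta)=Tf,\qquad\zeta_y|_{y=0}=0 .
\]
By \eqref{eq:energy} and \eqref{eq:coer}, the bilinear form obtained by testing with $\rho e^{-2\gamma x}\zeta'$ is bounded and coercive for the norm $\norm{\zeta}_\Vc+\sqrt\kappa\norm{\brak{y}^{1/2}\zeta_x}_\Hc$. The Lax--Milgram theorem gives a solution, and difference quotients show that all its $x$-derivatives have finite norm.

We claim that each $\norm{\zeta_n}_\Vc$ stays bounded as $\kappa\to0$. Assume this for the lower orders. Because $V$ now has bounded support in $y$, the differentiated energy estimate reads
\[
\norm{\zeta_n}_\Vc+\sqrt\kappa\norm{\zeta_{n+1}}_\Hc\le C_n\big(1+\norm{\zeta_n}_\Hc\big).
\]
The equation differentiated $n-1$ times, and \eqref{eq:ehr} with $\Theta^\flat=\tT$, give
\[
\norm{\zeta_n}_\Hc\le\eta\norm{\zeta_n}_\Vc+C_{n,\eta}\big(1+\kappa\norm{\zeta_{n+1}}_\Hc+\kappa\norm{\zeta_n}_\Hc\big).
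\]
Choosing $\eta$ and then $\kappa$ small proves the claim.

In the limit we obtain a solution of $\widetilde\Lc\zeta=Tf$, with the Neumann condition, which is smooth in $x$ with values in $\Vc$. We integrate \eqref{eq:energy} against $e^{-2\gamma x}$ over $(-\infty,1]$. Since $U(1,\cdot)\ge0$ and $f=0$ there, we get $\zeta=0$ for $x\le1$. The equation shows that $\Lc\zeta\in L^1_y$, so \eqref{eq:TL} and Lemma~\ref{lem:compact} give $\Lc\zeta=f$. Estimate \eqref{eq:W}, applied with truncated weights, gives rapid decay of $\zeta$. Interpolation gives the same for its $x$-derivatives, and the equation for its $y$-derivatives. Thus $\zeta\in\Xc$. \qed

\appendix
\section{Attached flows}\label{sec:attached}

Here we prove Proposition~\ref{prop:att}. The method is the classical one of von Mises and Oleinik \cite{OS}, adapted to profiles which grow linearly. Constants may now depend on $\delta$.

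\subsection{Comparison}

For a positive regular solution, regard $W=U^2/2$ as a function of $x$ and $\psi=\Psi$. Then $W_\psi=\Omega$, and
\begin{equation}\label{eq:vm}
W_x=\sqrt{2W}\,W_{\psi\psi}-P=\Omega_y-P,\qquad W|_{\psi=0}=0 .
\end{equation}
As $\psi\to\infty$ we have $W=\psi-\int^xP+{\rm const}+o(1)$. The function $W^\delta$ associated with $S^\delta$ extends continuously to $x=0$ with the value $\psi$, and
\begin{equation}\label{eq:Wd}
\max\big(\delta\psi,\ \psi-\tfrac32\kappa_\delta x^{2/3}\big)\le W^\delta\le\psi .
\end{equation}
For $c>0$, the function $cW^\delta(\sqrt c\,x,\psi)$ solves \eqref{eq:vm} with pressure gradient $c^{4/3}\kappa_\delta x^{-1/3}$ and initial value $c\psi$.

\begin{lemma}\label{lem:comp}
Let $W_1,W_2$ be solutions of the above kinds on $[x',x'']$, where $W_1$ may also be shifted to $W_1(x,\psi+\psi_0)$ with $\psi_0>0$. If $P_1\le P_2$ and $W_1\ge W_2$ at $x=x'$, then $W_1\ge W_2$ throughout.
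\end{lemma}

\begin{proof}
Let $W^\eta=W_1(x,\psi+\eta(1+x-x'))$ with $\eta>0$. Then $W^\eta>W_2$ at $x=x'$ and at $\psi=0$. The same holds for large $\psi$, by the behaviour at infinity and $P_1\le P_2$. At a first point of contact we would have
\[
W^\eta_x=\sqrt{2W_2}\,W^\eta_{\psi\psi}-P_1+\eta W^\eta_\psi>\p_xW_2 ,
\]
which is impossible. Now let $\eta\to0$.
\end{proof}

The linearized operator $\mathcal M=\p_x-U\p_\psi^2-W_{\psi\psi}/U$ satisfies
\begin{equation}\label{eq:M}
\mathcal M\Omega=0,\qquad\mathcal MW_x=-P',\qquad\mathcal M\big(xW_x+\tfrac23(\psi\Omega-W)\big)=-xP'-\tfrac13P .
\end{equation}
The last identity expresses the scaling invariance. By the first identity, the quotient of any function $Y$ by $\Omega$ solves a parabolic equation with no zeroth order term and with source $\mathcal MY/\Omega$. The maximum principle applies to such quotients.

\subsection{Regularity and continuation}

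Let $z=\sqrt{2\psi}$, and regard $w=\Omega-1$ and $\alpha=U/z$ as functions of $(x,z)$. Then $\p_y=\alpha\p_z$, and \eqref{eq:N} becomes
\begin{equation}\label{eq:z}
zw_x=(\alpha w_z)_z,\qquad\alpha w_z|_{z=0}=P,\qquad\alpha^2=2\int_0^1\big(1+w(x,tz)\big)\,t\ud t .
\end{equation}
Regularity of $\Omega$ is equivalent to rapid decrease of $w$ in $z$. When $\Omega$ is bounded above and away from zero, $\alpha$ is a smooth function of $w\in L^\infty$, and its differential is also bounded on $L^2(\mathrm dz)$. Let $[w]_0^2=\int w^2z\ud z$ and $[w]_1^2=[w]_0^2+\int w_z^2\ud z$, and let $[\,\cdot\,]_{-1}$ be the norm dual to $[\,\cdot\,]_1$. We have
\begin{equation}\label{eq:GN}
\norm{w}_{L^\infty}\les[w]_0^{1/3}\norm{w_z}_{L^2}^{2/3},\qquad\norm{w}_{L^2}\les[w]_0^{1/3}[w]_1^{2/3}.
\end{equation}
Testing \eqref{eq:z} with $\operatorname{sign}w$ and with $\brak{z}^{2m}w$ gives
\begin{equation}\label{eq:basic}
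\frac{d}{dx}\int|w|z\ud z\le|P|,\qquad\frac{d}{dx}[\brak{z}^mw]_0^2\les[\brak{z}^mw]_0^2+|P|\,|w(x,0)| .
\end{equation}

\begin{lemma}\label{lem:reg}
Let $\Omega$ be a regular solution on a bounded interval $[x',x'')$. Suppose that $\Omega$, $1/\Omega$, $\Omega_y$, the derivatives of $P$ and the norms $[\brak{z}^mw]_0$ are bounded. Then for each $\eta>0$ all weighted derivatives of $w$ are bounded on $[x'+\eta,x'')$, in terms of $\eta$ and these bounds only.
\end{lemma}

\begin{proof}
Let $w_n=\p_x^nw$, and assume that $[w_j]_0$ is bounded for $j<n$. Write
\[
\p_x^n(\alpha w_z)=\alpha\p_zw_n+(D\alpha\cdot w_n)w_z+G_n .
\]
Since $w_z$ is bounded, \eqref{eq:GN} shows that the middle term is at most $\eta'[w_n]_1+C_{\eta'}[w_n]_0$ in $L^2$. Also $\norm{G_n}_{L^2}\les1+[w_{n-1}]_1^2$, provided that $[w_j]_1$ is bounded for $j\le n-2$.

Testing the equation for $w_j$ with $w_j$ at fixed $x$, successively for $j=0,\dots,n-1$, gives $[w_j]_1^2\les1+[w_{j+1}]_0$. Hence $\norm{G_n}_{L^2}\les1+[w_n]_0$, and the equation for $w_{n-1}$ gives $[w_n]_{-1}\les1+[w_n]_0^{1/2}$. Testing the equation for $w_n$ now yields
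\[
\frac{d}{dx}[w_n]_0^2+c[w_n]_1^2\les1+[w_n]_0^2 .
\]
Since $[w_n]_0^2\le[w_n]_1[w_n]_{-1}$, the function $Y=[w_n]_0^2$ obeys $Y'+cY^{3/2}\le C(1+Y)$. It is therefore bounded at a positive distance from the left endpoint, whatever its initial value. This closes the induction. Weights follow by interpolation, and $z$-derivatives from \eqref{eq:z}.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $\Omega$ be a positive regular solution on $[x_0-\eta,x_0]$, and extend its pressure gradient $P$ smoothly to $x>x_0$. Then $\Omega$ continues as a positive regular solution, with pressure gradient $P$, up to some $x_*>x_0$. Either $x_*=\infty$, or $\inf_{[x_0,x_*)}\tau=0$.
\end{lemma}

\begin{proof}
Let $w^a$ be any rapidly decreasing smooth extension of $w$. Its residuals in \eqref{eq:z} vanish to infinite order at $x_0$. The correction $\varpi=w-w^a$ must solve a linear equation with coefficient $\alpha[w^a]$, forced by these residuals and by the flux $(\alpha[w]-\alpha[w^a])w_z$. On $[x_0,x_0+T]$ we impose $\varpi=\varpi_x=0$ at $x_0$ and use the norm $\sup[\varpi_x]_0+(\int[\varpi_x]_1^2\ud x)^{1/2}$. By \eqref{eq:GN}, the $x$-derivative of the flux is a Lipschitz function of $\varpi$ in the unit ball, with values in $L^2_{x,z}$ and with constant $O(T^{1/6})$. The linear energy estimate therefore gives a contraction for small $T$. Difference quotients in $x$, the weighted estimate in \eqref{eq:basic} and the equation show that the fixed point is a regular continuation.

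Suppose that a maximal continuation has $x_*<\infty$ and $\inf\tau>0$. The maximum principle for \eqref{eq:z} gives $\Omega\ge c>0$. The quotient $W_x/\Omega$ vanishes at $\psi=0$ and tends to $-P$ at infinity, so it is bounded by \eqref{eq:M}. By \eqref{eq:vm}, $|\Omega_y|\les\Omega$. Thus a large value of $\Omega$ persists on a unit interval in $y$, and the first bound in \eqref{eq:basic} shows that $\Omega$ is bounded. By Lemma~\ref{lem:reg} the solution extends smoothly to $x_*$, and then beyond it. This is a contradiction.
\end{proof}

\subsection{The upstream flow}

We prove Proposition~\ref{prop:att}(a). Start from Couette flow on $x\le0$, and continue it with $P_\ell=(1-\chi(x/\ell))P^\delta$. Since $0\le P_\ell\le P^\delta$, Lemma~\ref{lem:comp} gives $W^\delta\le W_\ell\le\psi$ for $x\geq 0$. Hence $\delta\le\tau\le1$, the solution is global by Lemma~\ref{lem:cont}, and $\delta\le\Omega^\ell\le1$. For $x\ge2\ell$ the two pressure gradients agree. By \eqref{eq:Wd} and Lemma~\ref{lem:comp},
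\[
W^\delta(x,\psi)\le W_\ell(x,\psi)\le W^\delta(x,\psi+C\ell^{2/3}).
\]
So $W_\ell\to W^\delta$ uniformly, and it remains to bound all derivatives uniformly in $\ell$.

On $[0,L+1]$ the norms $[\brak{z}^mw]_0$ are uniformly bounded by \eqref{eq:basic}, because $\int|P_\ell|\ud x\les1$. Since $|\alpha_z|\les1/z$, the function $Ce^{Cx-z}$ is a supersolution of \eqref{eq:z} in $z\ge1$ for large $C$. Therefore $|w|\les e^{-z}$, and $\psi\Omega-W=\psi w+(\psi-W)$ is uniformly bounded.

Now let $Y=xW_x+\frac23(\psi\Omega-W)$. It vanishes for $x\le0$ and at $\psi=0$, and it has a uniformly bounded limit as $\psi\to\infty$. Its source in \eqref{eq:M} is supported in $[\ell,2\ell]$, where it is $O(\ell^{-1/3})$. The maximum principle for $Y/\Omega$ gives $|Y|\les1$. Thus $\Omega_y=W_x+P_\ell$ is uniformly bounded for $\frac12\le x\le L+1$. Lemma~\ref{lem:reg} gives the required bounds on $[1,L]$. \qed

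\subsection{The downstream flow}

We prove Proposition~\ref{prop:att}(b). By Lemma~\ref{lem:cont}, a positive smooth extension $\widetilde P$ of $P$ gives a positive solution on an interval $[L,x']$. Choose instead an extension with $0\le P\le\widetilde P$ which vanishes near $x'$. By Lemmas~\ref{lem:comp} and~\ref{lem:cont}, the corresponding solution also exists on $[L,x']$, and $W(x',\psi)\ge c\psi$ for some $c\in(0,1)$. We compare it with $cW^\delta(\sqrt c\,(x-x'),\psi)$. This shows that any smooth continuation of $P$ with
\begin{equation}\label{eq:safe}
P(x)\le c^{4/3}\kappa_\delta\,(x-x')^{-1/3}\qquad(x>x')
\end{equation}
yields a global solution with $\tau\ge c\delta$.

We have $p(x')>0$. Let $p$ decrease smoothly to zero on $[x',x'+1]$, and put $M=\int_{-\infty}^{x'+1}p\ud x$. For $x\ge x'+1$ set
\[
p=-M\Lambda^{-1}\beta\big((x-x'-1)/\Lambda\big),\qquad\beta\in C_c^\infty(0,1),\qquad\int\beta=1 .
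\]
Then $p$ has compact support and zero integral. On the last piece $|P|\les\Lambda^{-2}$, so \eqref{eq:safe} holds for large $\Lambda$.

Beyond the support of $p$, the boundary condition in \eqref{eq:z} is the homogeneous Neumann condition. Hence $\Omega$ stays between two positive constants, $\int|w|z\ud z$ does not increase, and $\frac{d}{dx}[w]_0^2\le-c\norm{w_z}_{L^2}^2$. By \eqref{eq:GN},
\[
[w]_0^2\le\norm{w}_{L^\infty}\int|w|z\ud z\les[w]_0^{1/3}\norm{w_z}_{L^2}^{2/3},
\]
and so $[w]_0\to0$. Splitting the integral at $z=\eta$ and $z=1/\eta$, we obtain
\[
\norm{\Omega(x,\cdot)-1}_{L^1}\les\int|w|\ud z\les\eta+\eta^{-1}[w]_0
\]
for every $\eta\in(0,1)$. The left side therefore tends to zero as $x\to\infty$. \qed

\begin{thebibliography}{99}
\small
\bibitem{Br} Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, \emph{Nonlinearity} 12 (1999).
\bibitem{CM} D. Catherall and K. W. Mangler, The integration of the two-dimensional laminar boundary-layer equations past the point of vanishing skin friction, \emph{J. Fluid Mech.} 26 (1966).
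\bibitem{DMR} A.-L. Dalibard, F. Marbach and J. Rax, Linear and nonlinear parabolic forward-backward problems, arXiv:2203.11067.
\bibitem{DM} A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, \emph{Publ. Math. IH\'ES} 130 (2019).
\bibitem{DGV} H. Dietert and D. G\'erard-Varet, On the ill-posedness of the triple deck model, arXiv:2105.02053.
\bibitem{DWWZ} M. Dong, C. Wang, Q. Wu and Z. Zhang, On the classical solution for the steady triple-deck equations, arXiv:2508.12965.
\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, Boundary-layer separation beyond the square-root law, arXiv:2610.01689.
\bibitem{GIM} D. G\'erard-Varet, S. Iyer and Y. Maekawa, Improved well-posedness for the Triple-Deck and related models via concavity, arXiv:2205.15829.
\bibitem{Go} S. Goldstein, On laminar boundary-layer flow near a position of separation, \emph{Quart. J. Mech. Appl. Math.} 1 (1948).
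\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982).
\bibitem{IMa} S. Iyer and Y. Maekawa, Local rigidity of the Couette flow for the stationary Triple-Deck equations, arXiv:2405.10532.
\bibitem{IM} S. Iyer and N. Masmoudi, Reversal in the stationary Prandtl equations, arXiv:2203.02845.
\bibitem{IV} S. Iyer and V. Vicol, Real analytic local well-posedness for the Triple Deck, \emph{Comm. Pure Appl. Math.} 74 (2021); arXiv:1905.07640.
\bibitem{MW} N. Masmoudi and T. K. Wong, On the $H^s$ theory of hydrostatic Euler equations, \emph{Arch. Ration. Mech. Anal.} 204 (2012).
\bibitem{Me} A. F. Messiter, Boundary-layer flow near the trailing edge of a flat plate, \emph{SIAM J. Appl. Math.} 18 (1970).
\bibitem{Ne} V. Ya. Neiland, Theory of laminar boundary layer separation in supersonic flow, \emph{Fluid Dyn.} 4 (1969).
\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.
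\bibitem{Ru} A. I. Ruban, Asymptotic theory of short separation regions on the leading edge of a slender airfoil, \emph{Fluid Dyn.} 17 (1982).
\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, Boundary layer separation and local behavior for the steady Prandtl equation, \emph{Adv. Math.} 389 (2021).
\bibitem{Sm} F. T. Smith, Laminar flow over a small hump on a flat plate, \emph{J. Fluid Mech.} 57 (1973).
\bibitem{SBJH} F. T. Smith, P. W. M. Brighton, P. S. Jackson and J. C. R. Hunt, On boundary-layer flow past two-dimensional obstacles, \emph{J. Fluid Mech.} 113 (1981).
\bibitem{St} K. Stewartson, On the flow near the trailing edge of a flat plate II, \emph{Mathematika} 16 (1969).
\bibitem{SSK} K. Stewartson, F. T. Smith and K. Kaups, Marginal separation, \emph{Stud. Appl. Math.} 67 (1982).
\bibitem{Str} B. S. Stratford, The prediction of separation of the turbulent boundary layer, \emph{J. Fluid Mech.} 5 (1959).
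\bibitem{Ti} E. C. Titchmarsh, The zeros of certain integral functions, \emph{Proc. London Math. Soc.} 25 (1926).
\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, \emph{Comm. Pure Appl. Math.} 28 (1975).
\end{thebibliography}

\end{document}
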